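\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\title{Coherent sheaves with bounds on convex domains and the bounded extension problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Residue currents give integral formulas which lift sections of a coherent sheaf. In this paper we construct such a formula on an arbitrary bounded convex domain, with estimates that do not depend on the shape of the domain. As an application we solve the bounded extension problem for all analytic subspaces, defined near the closure, of convex domains of finite type, and for all distinguished varieties in the polydisc: a function has a bounded extension if and only if it has uniformly bounded extensions to small intrinsic balls. For a reduced subspace of pure dimension, all bounded functions extend if and only if all scaling limits of the subspace are reduced. We also show that the local criterion fails for an algebraic hypersurface in the five-dimensional polydisc.
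\end{abstract}

\section{Introduction}
Let $D$ be a bounded convex domain in $\C^n$, and let
\begin{equation}\label{eq: presentation}
0\longrightarrow \mathcal K\longrightarrow \OO^r\longrightarrow \mathfrak F\longrightarrow 0
\end{equation}
be an exact sequence of coherent sheaves near $\overline D$. In \cite{AW07}, Andersson and Wulcan described $\mathcal K$ by means of a residue current, and obtained integral formulas for the division and lifting problems attached to \eqref{eq: presentation}. In \cite{Wei24}, Wei carried the current and its duality principle over to cohesive modules. These results decide when an equation can be solved. They do not say how large the solution must be when $\mathfrak F$ has singularities on $\partial D$.

The classical question of this kind is the \emph{bounded extension problem}: if $\mathfrak F=\OO_V$, which holomorphic functions on $V\cap D$ are restrictions of functions in $H^\infty(D)$? For $V$ smooth and $D$ strictly pseudoconvex, all bounded functions are, by theorems of Henkin \cite{Hen72} and Amar \cite{Ama83}. This fails for singular $V$. It also fails for smooth $V$ in convex domains of finite type, see \cite{DM97}. In such domains it holds for affine $V$ by \cite{DM01}, and Alexandre \cite{Ale06} found a condition on smooth $V$ which is sufficient and nearly necessary. See \cite[Section 2.5]{Die05} for an account of the problem.

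In the current paper we give conditions which are necessary and sufficient. For $\zeta\in D$ let $1/\|v\|_\zeta$ be the largest radius of a disc $\{\zeta+\lambda v\}$ centered at $\zeta$ and contained in $D$, and put $B(\zeta,\rho)=\{z:\|z-\zeta\|_\zeta<\rho\}$. For $f\in\mathfrak F(D)$ and $0<\rho\le 1/2$ we define the \emph{local norm}
\begin{equation}\label{eq: local norm}
\|f\|_\rho:=\sup_{\zeta\in D}\ \inf\Big\{\sup_{B(\zeta,\rho)}|u| \ :\ u\in\OO^r(B(\zeta,\rho))\text{ is a lift of }f\Big\}.
\end{equation}
Let $V$ be a closed complex subspace of a neighborhood of $\overline D$. Suppose that $D$ is of finite type, or that $D$ is the polydisc and $V$ is a curve which leaves it only through the torus. We prove that
\begin{equation}\label{eq: main introduction}
f \text{ extends to a function in } H^\infty(D)\quad\Longleftrightarrow\quad \|f\|_\rho<\infty .
\end{equation}
Here $V$ may be singular on $\partial D$, non-reduced, and tangent to $\partial D$. See Theorem \ref{thm: extension}. When $V$ is reduced and of pure dimension, we deduce that \emph{every} bounded function extends if and only if the limits of $V$, under the rescalings which normalize the balls $B(\zeta,\rho)$, are reduced. See Theorem \ref{thm: criterion}.

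Both results come from a lifting formula which holds for every coherent sheaf and every bounded convex domain, with no regularity of the boundary. It writes a lift of $f$ as a sum of rapidly decaying terms, one for each small ball. See Theorem \ref{thm: atoms}. The new point is that we do not estimate a fixed residue current. We flatten the family of all affine rescalings of $\mathfrak F$, and this gives Hefer decompositions with the same bounds on all balls.

Some hypothesis is needed in \eqref{eq: main introduction}: in Theorem \ref{thm: counterexample} we show that it fails for an algebraic hypersurface in $\D^5$. We do not settle the case of arbitrary curves in the polydisc, and for $r>1$ our bound has a logarithmic loss, see Remark \ref{rmk: modules}.

The plan of the paper is as follows. Section \ref{section: review} reviews flat families and weights, and Section \ref{section: geometry} collects the geometry of convex domains that we use. In Section \ref{section: Hefer} we prove the uniform Hefer decomposition, and in Section \ref{section: formula} the lifting formula. Section \ref{section: extension} treats the extension problem and Section \ref{section: counterexample} the counterexample.

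\subsection*{Related works}
The closest published results are those of Alexandre and Mazzilli \cite{AM11,AM18}. They consider singular hypersurfaces in strictly pseudoconvex domains, impose conditions on each Koranyi ball, and obtain extensions in BMO. The idea of adapting the residue construction to a covering by such balls is theirs. In the polydisc, Henkin and Polyakov \cite{HP84} treated varieties in general position, and Knese \cite{Kne10} treated distinguished varieties in the bidisc without singularities on the torus.

Our formula is modeled on those of \cite{And03,And06,AW07}. The passage from \v{C}ech cochains with values in a Koszul complex to integral kernels goes back to Toledo and Tong \cite{TT78}; see \cite{JL21} for its use with residue currents. The coordinates in Section \ref{section: geometry} are a variant of McNeal's \cite{McN94}. The function in Section \ref{section: counterexample} is a lacunary sum along a hyperbola, of the kind familiar from hyperbolic cross approximation \cite{Tem95}.

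\section{A review of flat families and weights}\label{section: review}
We use Cartan's Theorems A and B, and the closedness of coherent subsheaves of $\OO^r$ under locally uniform convergence, without further comment.

\subsection{Local flattening}
Recall that the strict transform of a sheaf under a local blow-up of the base is its pull-back modulo the sections supported over the exceptional divisor.

\begin{thm}[\cite{HLT73}, Th\'eor\`eme 4]\label{thm: flattening}
Let $T$ and $Y$ be complex manifolds, $\mathcal G$ a coherent sheaf on $T\times Y$, and $T_0\subset T$, $L\subset Y$ compact sets. There are finitely many maps $\pi_\nu:T_\nu\to T$, each a finite composition of local blow-ups with nowhere dense centers, and compact sets $K_\nu\subset T_\nu$, such that $T_0\subset\bigcup\pi_\nu(K_\nu)$ and the strict transform $\mathcal G_\nu$ is flat over $T_\nu$ near $K_\nu\times L$.
\end{thm}

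\begin{rmk}
In \cite{HLT73} the theorem is stated for a morphism of complex spaces and one point of the base. The form above follows by applying it to the space with structure sheaf $\OO\oplus\mathcal G$, and using compactness and the openness of flatness \cite{Fri67}. Over an open subset of $T$ on which $\mathcal G$ is already flat, $\mathcal G_\nu$ is the ordinary pull-back.
\end{rmk}

\subsection{Convergent resolutions}
The following is a standard consequence of Douady's theorem on privileged neighborhoods.

\begin{prop}\label{prop: convergent}
Let $\Omega'\Subset\Omega$ be convex open sets in $\C^q$. Let $(E_\bullet,\partial^k)$, $k\in\mathbb N\cup\{\infty\}$, be complexes on $\Omega$ with the same free terms $E_0,E_1,\ldots$ of finite rank. Suppose that they are exact in positive degrees and that $\partial^k\to\partial^\infty$ locally uniformly. Then there is a $C$ such that, for large $k$, every bounded section $s$ of the sheaf $\partial^kE_1$ on $\Omega$ equals $\partial^ku$ on $\Omega'$ for some $u$ with $\sup_{\Omega'}|u|\le C\sup_\Omega|s|$.
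\end{prop}
\begin{proof}
By \cite[Section 7]{Dou66}, every point has arbitrarily small compact polycylinders $P$ as neighborhoods with the following property: the sections of $(E_\bullet,\partial^\infty)$ which are continuous on $P$ and holomorphic inside form a complex of Banach spaces that is exact in positive degrees and has closed images. So for such a section $y$ of $E_j$, $j\ge1$, there is an $x$ with $\|x\|\le C\|y\|$ and $\|y-\partial^\infty x\|\le C\|\partial^\infty y\|$. For large $k$ we get
$$
\|y-\partial^kx\|\le C\|\partial^ky\|+\tfrac12\|y\|.
$$
By iteration, $\partial^ky$ has a preimage of norm at most $3C\|\partial^ky\|$. This proves the claim locally, in each degree.

Now lift $s$ locally to a $0$-cochain $c^0$ in $E_1$. After successive refinements of the covering, solve $\partial^kc^j=\check dc^{j-1}$ with bounds, where $\check d$ is the \v{C}ech differential. We use alternating cochains and coverings of multiplicity at most $2q+1$, so that $c^{2q}$ is a cocycle. If $c^j$ is a cocycle and $j\geq 1$, then Theorem B for $\OO$ and the open mapping theorem give, after shrinking, $c^j=\check db$ with bounds. We replace $c^{j-1}$ by the cocycle $c^{j-1}-\partial^kb$. At the end $c^0$ is the required $u$. The coverings and constants do not depend on $k$.
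\end{proof}

Suppose that a sheaf on $T_\nu\times\Omega$ is flat over $T_\nu$. Near a point of $T_\nu$, and after shrinking $\Omega$, any presentation of it continues to a free resolution. By flatness this restricts to a resolution on each fiber. Hence Proposition \ref{prop: convergent} applies along every convergent sequence in $T_\nu$.

\subsection{Weights}
We consider forms in $\zeta$ which depend holomorphically on a parameter $z$. Let $\delta$ be the contraction with $2\pi i\sum(\zeta_k-z_k)\partial/\partial\zeta_k$ and let $\nabla=\delta-\dbar$. A \emph{weight} is a smooth form $g=g_0+\dots+g_n$, with $g_k$ of bidegree $(k,k)$, such that $\nabla g=0$ and $g_0=1$ at $\zeta=z$. Products of weights are weights.

\begin{prop}[\cite{And03}]\label{prop: weight}
If $g$ is a weight with compact support and $u$ is holomorphic near its support, then $u(z)=\int u\,g$.
\end{prop}

We will need one example. Fix $z_0$ and a cut-off function $\chi$ equal to $1$ near $z_0$. Put $s=\partial|\zeta-z_0|^2$. For $z$ near $z_0$ the form $\beta=(1-\chi)s/\nabla s$ is smooth on $\C^n$, and
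\begin{equation}\label{eq: local weight}
g'=1-\nabla\beta
\end{equation}
is a weight supported in $\supp\chi$.

\section{The geometry of convex domains}\label{section: geometry}
Let $d(\zeta)$ be the distance from $\zeta$ to $\partial D$, and put
$$
\kappa(\zeta,z):=1+\|z-\zeta\|_\zeta .
$$
Let $\ell$ run over the nonconstant complex affine functions with $\re\ell>0$ on $D$, and let $\ell'$ be the linear part of $\ell$. By convexity, $\|v\|_\zeta=\sup_\ell|\ell'(v)|/\re\ell(\zeta)$ and $d(\zeta)=\inf_\ell\re\ell(\zeta)/|\ell'|$. Since $|\re\ell(z)/\re\ell(\zeta)-1|\le\|z-\zeta\|_\zeta$, we have for $\zeta,z\in D$
\begin{gather}
\|v\|_\zeta\le\kappa(\zeta,z)\|v\|_z,\qquad d(z)\le\kappa(\zeta,z)d(\zeta),\label{eq: one sided}\\
\tfrac23\|v\|_\zeta\le\|v\|_z\le2\|v\|_\zeta\quad\text{if }\|z-\zeta\|_\zeta\le\tfrac12.\label{eq: two sided}
\end{gather}
Moreover $|v|/\operatorname{diam}D\le\|v\|_\zeta\le|v|/d(\zeta)$.

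\begin{lemma}\label{lemma: coordinates}
For each $\zeta\in D$ there are affine coordinates $w$ centered at $\zeta$ such that $\re w_k>-1$ on $D$ and
$$
|w(z)|\le\|z-\zeta\|_\zeta\le n|w(z)|,\qquad\text{where }|w|:=\max_k|w_k|.
$$
\end{lemma}
\begin{proof}
The linear forms $\lambda$ with $\re\lambda(z-\zeta)>-1$ on $D$ form a compact set, and $\|v\|_\zeta$ is the maximum of $|\lambda(v)|$ on it. Choose $\lambda_1,\dots,\lambda_n$ in this set with $|\det(\lambda_1,\dots,\lambda_n)|$ maximal. By Cramer's rule every other element is $\sum c_k\lambda_k$ with $|c_k|\le1$. Take $w_k=\lambda_k(z-\zeta)$.
\end{proof}

We call these \emph{adapted coordinates}. We have $z=\zeta+Aw$, with $\|A\|$ bounded in terms of $n$ and $\operatorname{diam}D$. The function
\begin{equation}\label{eq: peak}
\psi(w):=\prod_k(2+w_k)^{-1}
\end{equation}
and its derivatives are $O((1+|w|)^{-1})$ on $\{\re w_k>-3/2\text{ for all }k\}$.

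For small $\epsilon>0$ choose a maximal family of disjoint balls $B(\zeta_i,\epsilon)$, and adapted coordinates $w^i$ at $\zeta_i$. We call it an \emph{$\epsilon$-net}. By \eqref{eq: two sided} the balls $B(\zeta_i,5\epsilon)$ cover $D$. If $B(\zeta_i,1/2)$ meets $B(\zeta_j,1/2)$, then the two norms agree up to a factor $3$. Hence the affine change from $w^i$ to $w^j$ has bounded coefficients, and a comparison of volumes bounds the number of such $j$ for each $i$. So there is a partition of unity $(\chi_i)$ with $\supp\chi_i\subset\{|w^i|<10\epsilon\}$ whose derivatives in the coordinates $w^i$ are bounded. All these bounds depend only on $n$ and $\epsilon$.

\section{A uniform Hefer decomposition}\label{section: Hefer}
In this section $\mathfrak F=\OO^r/\mathcal K$ is defined on a convex open set $U$. We fix convex open sets $U'\Subset U_1\Subset U$ and a number $R$.

\subsection{The family of affine rescalings}\label{subsection: family}
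Let $T$ be the space of all pairs $t=(b,A)$, where $b\in\C^n$ and $A$ is an $n\times n$ matrix. Let $T_0=\{|b|\le R,\ \|A\|\le R\}$. On $T\times U\times\C^{n+1}$, with coordinates $(t,z,w_0,w)$, consider
$$
\mathcal G:=\OO^r\big/\big(\mathcal K,\ w_0(z-b)-Aw\big).
$$
Where $A$ is invertible we can eliminate $w$, so $\mathcal G$ is flat over $T$ there. We apply Theorem \ref{thm: flattening} with $L=\overline{U_1}\times\{0\}$. The sheaves $\mathcal G_\nu$ are quotients of $\OO^r$ which are invariant under the dilations of $\C^{n+1}$. After shrinking $T_\nu$ around $K_\nu$, they are therefore flat on all of $T_\nu\times U_1\times\C^{n+1}$.

A dilation invariant coherent subsheaf contains the homogeneous components of its germs along the zero section. So the relations of $\mathcal G_\nu$ are generated, locally in $(t,z)$, by finitely many homogeneous polynomials in $(w_0,w)$. This has two consequences.
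\begin{enumerate}
\item The part $\mathcal G_{\nu,m}$ of degree $m$ is a coherent sheaf on $T_\nu\times U_1$. It is flat over $T_\nu$, since its stalks are direct summands of stalks of $\mathcal G_\nu$. If $A$ is invertible, its restriction to the fiber is $\mathfrak F$, via $w_0=1$ and $w=A^{-1}(z-b)$.
\item The restriction $\mathcal H_\nu$ of $\mathcal G_\nu$ to $\{w_0=1\}$ is flat over $T_\nu$. Indeed, on $\{w_0\ne0\}$ the sheaf $\mathcal G_\nu$ is the pull-back of $\mathcal H_\nu$ by the submersion $(w_0,w)\mapsto w/w_0$.
\end{enumerate}

\subsection{Solving the Koszul equation with bounds}
Let $(b,A)\in T_0$ with $A$ invertible. We write $z=b+Aw$ and $\zeta=b+A\xi$, so that $\delta$ is the contraction with $2\pi i\sum(\xi_k-w_k)\partial/\partial\xi_k$. Put $\Delta_\lambda=\{|\xi|<\lambda\}$.

\begin{defi}
A $\C^r$-valued holomorphic $p$-form in $\xi$ on $\Delta_\lambda\times U$ has \emph{order $m$ and size at most $C$} if it can be written as $\sum_{|\alpha|\le m}w^\alpha\phi_\alpha(\xi,z)$, where the coefficients of the holomorphic forms $\phi_\alpha$ are bounded by $C$.
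\end{defi}

We write $\equiv$ for congruence modulo the pull-back of $\mathcal K$ by $(\zeta,z)\mapsto z$. The functions $\zeta_k-z_k$ form a regular sequence on the pull-back of $\mathfrak F$. So modulo $\mathcal K$ the Koszul complex given by $\delta$ is exact in positive degrees, and its cokernel is $\mathfrak F$ on the diagonal.

\begin{prop}\label{prop: Hefer}
Given $m$ and $0<\lambda'<\lambda$, there are $m'$ and $C$, independent of $(b,A)$, with the following property. Let $\phi$ be a $(p-1)$-form of order $m$ and size at most $1$ on $\Delta_\lambda\times U$ which is locally $\delta$-exact modulo $\mathcal K$. Then $\phi\equiv\delta\theta$ for a $p$-form $\theta$ of order $m'$ and size at most $C$ on $\Delta_{\lambda'}\times U'$.
\end{prop}
\begin{proof}
Choose a convex open set $\Omega$ with $\Delta_{\lambda'}\times U'\Subset\Omega\Subset\Delta_\lambda\times U_1$. Adjoin the variable $\xi$ and form the Koszul complex of $\mathcal G_\nu$ with respect to the functions $2\pi i(\xi_kw_0-w_k)$. Its part of degree $M$ is
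\begin{equation}\label{eq: Koszul degree M}
0\to\Lambda^n\C^n\otimes\mathcal G_{\nu,M-n}\to\dots\to\C^n\otimes\mathcal G_{\nu,M-1}\to\mathcal G_{\nu,M}.
\end{equation}
We claim that for large $M$ this is a resolution of a flat sheaf near $K_\nu\times\overline\Omega$.

Where $w_0\ne0$, the functions $\xi_k-w_k/w_0$ form a regular sequence, because $\mathcal G_\nu$ does not depend on $\xi$. Where $w_0=0$ and $w\ne0$, one of the functions is a unit. So the higher Koszul homology is supported on the zero section, and is locally killed by a power of the ideal $(w_0,w)$. The cycles are locally generated by finitely many homogeneous elements. Hence near a compact set the higher homology vanishes in large degrees. Once $M$ exceeds the degrees of the generating relations of $\mathcal G_\nu$, the cokernel of \eqref{eq: Koszul degree M} is obtained by putting $w_0=1$ and $w=\xi$ in them. It is then the flat sheaf $\mathcal H_\nu$. This proves the claim.

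Fix $M\ge m+n$ which works for all $\nu$, and put $m'=M$. The terms of \eqref{eq: Koszul degree M} are flat, so by the claim the cokernel of each differential is flat. The cokernel in degree $p-1$ is a quotient of the free sheaf of $(p-1)$-forms with values in $\C^r$-valued polynomials of degree $M-p+1$. It is presented by the Koszul differential together with the relations of $\mathcal G_{\nu,M-p+1}$.

Suppose that there is no uniform $C$. Take a sequence of parameters along which the best constant tends to infinity. After passing to a subsequence, it lifts to a convergent sequence in some $K_\nu$. On each of these fibers, the coefficients $(\phi_\alpha)$ of an admissible $\phi$ define a bounded section of the free sheaf. By hypothesis it lies in the image of the presentation. Proposition \ref{prop: convergent} gives a preimage with a uniform bound. The relations map to $\mathcal K$, so the Koszul component of this preimage is a solution $\theta$ of bounded size. This is a contradiction.
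\end{proof}

\section{A lifting formula on convex domains}\label{section: formula}
\begin{thm}\label{thm: atoms}
Let $\mathfrak F=\OO^r/\mathcal K$ be coherent near a compact convex set $K\subset\C^n$, and let $0<\rho\le1/2$. There is an $\epsilon>0$, and for each $N$ a constant $C$, with the following property. Let $D\subset K$ be any convex domain, $(\zeta_i)$ an $\epsilon$-net in $D$, and $f\in\mathfrak F(D)$ a section with $\|f\|_\rho<1$. Then $f$ has a lift $F=\sum_ia_i$, where the series converges locally uniformly, $a_i\in\OO^r(D)$, and
\begin{equation}\label{eq: atoms}
|a_i(z)|\le C\kappa(\zeta_i,z)^{-N},\qquad|da_i(z)v|\le C\kappa(\zeta_i,z)^{-N}\|v\|_{\zeta_i}.
\end{equation}
Moreover $a_i=0$ unless $B(\zeta_i,1/2)$ meets $\supp\mathfrak F$.
\end{thm}
\begin{proof}
We may assume $\rho\le1/20$ and $N\ge2n+2$. Choose convex open sets $U^0\Supset\dots\Supset U^n\supset K$ on which $\mathfrak F$ is defined. Put $\lambda_0=\rho/n$ and $\lambda_p=\lambda_{p-1}/(20n)$. Take $\epsilon$ so small that $10\epsilon<\lambda_{n+1}$ and that, whenever $\supp\chi_i$ meets $\supp\chi_j$,
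$$
\{|w^i|<2\lambda_p\}\subset\{|w^j|<\lambda_{p-1}\}\quad(1\le p\le n+1),\qquad B(\zeta_j,\rho)\subset B(\zeta_i,1/2).
$$
This is possible by \eqref{eq: two sided} and Lemma \ref{lemma: coordinates}.

\emph{Step 1: A \v{C}ech cochain.} We consider all tuples $I=(i_0,\dots,i_p)$ for which the supports of the $\chi_{i_k}$ have a common point. Choose lifts $u_i$ of $f$ on $B(\zeta_i,\rho)$ with $|u_i|\le1$, and take $u_i=0$ if this ball misses $\supp\mathfrak F$. Put $\theta^0_i(\zeta,z)=u_i(\zeta)$. We construct inductively $p$-forms $\theta^p_I$ on $\{|w^{i_0}(\zeta)|<\lambda_p\}\times U^p$ such that
\begin{equation}\label{eq: zigzag}
\delta\theta^p\equiv(-1)^p\check d\theta^{p-1}.
\end{equation}
For $p=1$ the right hand side is zero in $\mathfrak F$ on the diagonal. For $p>1$ it is $\delta$-closed modulo $\mathcal K$. So it is locally exact, and Proposition \ref{prop: Hefer} applies in the coordinates $w^{i_0}$. We obtain forms $\theta^p_I$ of a fixed order $m$ and of bounded size, independently of $I$, $D$ and $f$. We take $\theta^p_I=0$ whenever the right hand side is zero. Since $\delta$ is injective on $n$-forms, \eqref{eq: zigzag} also holds for $p=n+1$ with $\theta^{n+1}=0$.

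For a $p$-cochain $c$ of holomorphic forms put
$$
W(c):=\sum_I\chi_{i_0}\,\dbar\chi_{i_1}\wedge\dots\wedge\dbar\chi_{i_p}\wedge c_I .
$$
We have $\delta W(c)=(-1)^pW(\delta c)$. Since $\sum\chi_i=1$, we also have $\dbar W(c)=W(\check dc)$. Therefore
$$
\Theta:=\sum_{p=0}^nW(\theta^p)\qquad\text{satisfies}\qquad\nabla\Theta\equiv0,
$$
in the sense that for each $\zeta$ the coefficients are sections of $\mathcal K$ in $z$. Let $\Theta_i$ be the sum of the terms with $i_0=i$. It vanishes unless $B(\zeta_i,1/2)$ meets $\supp\mathfrak F$.

\emph{Step 2: A weight.} With $\xi=w^j(\zeta)$, $w=w^j(z)$, and $\psi$ as in \eqref{eq: peak}, put
$$
q_j:=\frac1{2\pi i\,\psi(\xi)}\sum_k\Big(\int_0^1\partial_k\psi\big(w+s(\xi-w)\big)\,ds\Big)d\xi_k,\qquad q:=\sum_j\chi_jq_j .
$$
Then $\delta q_j=1-\psi(w)/\psi(\xi)$, and we get a weight
$$
g:=(1-\nabla q)^{N+m+n}=\Big(\sum_j\chi_j\frac{\psi(w^j(z))}{\psi(w^j(\zeta))}+\dbar q\Big)^{N+m+n}.
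$$
Let $D_i$ be the $c$-neighborhood of $D$ for the norm $\|\cdot\|_{\zeta_i}$. For a small fixed $c$ we have $D_i\subset U^n$, and $\re w^j_k>-3/2$ on $D_i$ whenever $\supp\chi_j$ meets $\supp\chi_i$. Let $\zeta\in\supp\chi_i$ and $z\in D_i$. The scalar term in the last bracket is then $O(\kappa(\zeta_i,z)^{-1})$, and $\dbar q$ is bounded in the coordinates $w^i$. So in these coordinates $g=O(\kappa(\zeta_i,z)^{-N-m})$, while $\Theta_i=O(\kappa(\zeta_i,z)^m)$. Hence
$$
a_i(z):=\int\Theta_i\wedge g
$$
satisfies the first inequality of \eqref{eq: atoms} on $D_i$. The second follows from Cauchy's estimate.

Let $z$ range over a compact subset of $D$. By \eqref{eq: one sided}, $\kappa(\zeta,z)\ge d(z)/d(\zeta)$. So the Euclidean coefficients of $\Theta_i\wedge g$ and $\nabla\Theta\wedge g$ are $O(d(\zeta)^{N-2n-1})$. It follows that $\sum a_i$ converges to $F=\int_D\Theta\wedge g$, and that Stokes' theorem below produces no boundary term.

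\emph{Step 3: $F$ is a lift of $f$.} Fix $z_0\in D$, and a ball around $z_0$ so small that every $\supp\chi_i$ which meets it contains $z_0$. Let $o$ be one such index. After shrinking the ball we can define on it $\sigma^p_I:=\theta^{p+1}_{oI}$ and $\Sigma:=\sum_pW(\sigma^p)$. By \eqref{eq: zigzag},
$$
\delta W(\sigma^0)\equiv u_o(\zeta)-W(\theta^0),\qquad\delta W(\sigma^p)\equiv\dbar W(\sigma^{p-1})-W(\theta^p)\quad(1\le p\le n).
$$
So $\Theta\equiv u_o(\zeta)-\nabla\Sigma$ on the ball. Take $g'=1-\nabla\beta$ as in \eqref{eq: local weight}, supported in the ball. For $z$ near $z_0$, Stokes' theorem and Proposition \ref{prop: weight} give
\begin{align*}
\int\Theta\wedge g\wedge g'&\equiv\int u_o\,g\wedge g'=u_o(z),\\
\int\Theta\wedge g\wedge(1-g')&=-\int\nabla\Theta\wedge g\wedge\beta\equiv0.
\end{align*}
Here we used that integrals of sections of $\mathcal K$ are sections of $\mathcal K$. Thus $F\equiv u_o$ near $z_0$.
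\end{proof}

\section{The bounded extension problem}\label{section: extension}
From now on $V$ is a closed complex subspace of a neighborhood of $\overline D$, with ideal sheaf $\mathcal I$, and $\mathfrak F=\OO/\mathcal I$.

\subsection{Nested subspaces}
The next condition says that if two balls centered on $V$ are close to a common point, then the one nearer to the boundary is smaller in \emph{every} direction.

\begin{defi}
We say that $V$ is \emph{nested} in $D$ if there are $C,a,\eta>0$ such that
\begin{equation}\label{eq: nested}
\|v\|_\zeta\le C\big(\kappa(\zeta,z)\kappa(\xi,z)\big)^a\Big(\frac{d(\xi)}{d(\zeta)}\Big)^\eta\|v\|_\xi
\end{equation}
for all $v\in\C^n$, all $z\in D$, and all $\zeta,\xi\in V\cap D$ with $d(\xi)\le2d(\zeta)$.
\end{defi}

Recall that a smoothly bounded convex domain is of \emph{finite type} if, for some $m$, every complex line has order of contact at most $m$ with its boundary.

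\begin{prop}\label{prop: finite type}
If $D$ is of finite type, then every $V$ is nested in $D$.
\end{prop}
\begin{proof}
We may assume $0\in D$ and $d\le1$. Let $\mu$ be the Minkowski functional of $D$. It is smooth outside $0$, and $1-\mu\asymp d$ on $D$. Write $z_t=(1-t)z$. We first show that
\begin{equation}\label{eq: ray}
\|v\|_{p_t}\le C(s/t)^{1/m}\|v\|_{p_s}\qquad(p\in\partial D,\ 0<s\le t\le1).
\end{equation}
For $|v|=1$ put $h(\tau)=\max_{|\lambda|\le\tau}(\mu(p+\lambda v)-1)$. By convexity this is also the maximum of the absolute value. Let $c_k$ be the norm of the term of degree $k$ in the Taylor expansion in $\lambda,\overline\lambda$. By finite type and compactness, $\sum_{k=1}^mc_k$ is bounded below. So $h(\tau)\asymp\sum_{k=1}^mc_k\tau^k$ for small $\tau$, uniformly in $p$ and $v$. It follows that $h(\tau')\le C(\tau'/\tau)^mh(\tau)$ for $\tau\le\tau'$ in a bounded range. For $s\le1/2$ we have $1/\|v\|_{p_s}=(1-s)\tau$, where $h(\tau)=s/(1-s)$. This gives \eqref{eq: ray} for $t\le1/2$. For $t\ge1/2$ the norms $\|\cdot\|_{p_t}$ are all comparable, so \eqref{eq: ray} holds in general.

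Now let $\zeta,\xi,z$ be as in \eqref{eq: nested}. From \eqref{eq: ray} we get
\begin{equation}\label{eq: ray interior}
\|v\|_{\xi_S}\le C(d(\xi)/S)^{1/m}\|v\|_\xi\qquad(0<S\le1).
\end{equation}
Put $t=d(\zeta)$ and $S=\min\{1,C_1\kappa(\xi,z)^mt\}$. If $C_1$ is large, then $\|z_S-\xi_S\|_{\xi_S}\le1/2$: this follows from \eqref{eq: ray interior} when $S<1$, and is trivial when $S=1$. Since $\|z_t-z\|_\zeta\le|z|$, we have $\kappa(\zeta,z_t)\le C\kappa(\zeta,z)$. Since $z_t=(t/S)z_S+(1-t/S)z$, we have $\|v\|_{z_t}\le(S/t)\|v\|_{z_S}$. So \eqref{eq: one sided} and \eqref{eq: two sided} give
$$
\|v\|_\zeta\le C\kappa(\zeta,z)\|v\|_{z_t}\le C\kappa(\zeta,z)\kappa(\xi,z)^m\|v\|_{\xi_S}.
$$
Together with \eqref{eq: ray interior} and $S\ge t$, this is \eqref{eq: nested} with $a=m$ and $\eta=1/m$.
\end{proof}

A curve $V$ near $\overline{\D^n}$ is a \emph{distinguished variety} if the closure of $V\cap\D^n$ meets $\partial\D^n$ only in the torus, compare \cite{AgM05}. We allow arbitrary singularities and multiplicities.

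\begin{prop}\label{prop: distinguished}
Every distinguished variety is nested in $\D^n$.
\end{prop}
\begin{proof}
Let $\gamma$ parametrize a branch of $V$ at a boundary point of $V\cap\D^n$. The functions $h_j=-\log|\gamma_j|$ are harmonic and vanish at $0$. They all vanish on the boundary of $G=\gamma^{-1}(\D^n)$. Hence near $0$ the set $G$ is a union of some of the sectors which make up $\{h_1>0\}$. Each of these is mapped conformally onto a half-disc by a branch of $\log\gamma_1$. There $h_j$ is harmonic and vanishes on the diameter, so $h_j\le Ch_1$ near $0$ by reflection. By symmetry and compactness, the numbers $1-|\zeta_j|$ are all comparable on $V\cap\D^n$. Thus $\|v\|_\zeta\asymp|v|/d(\zeta)$ there, which gives \eqref{eq: nested} with $\eta=1$.
\end{proof}

\subsection{The local criterion}
\begin{thm}\label{thm: extension}
Let $V$ be nested in $D$. In particular, $D$ may be any convex domain of finite type and $V$ arbitrary, or $V$ may be any distinguished variety in $D=\D^n$. Then for $0<\rho\le1/2$ there is a $C$ such that every $f\in\OO_V(V\cap D)$ satisfies
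$$
\|f\|_\rho\le\inf\Big\{\sup_D|F|\ :\ F\in\OO(D),\ F|_V=f\Big\}\le C\|f\|_\rho .
$$
\end{thm}
\begin{proof}
The first inequality is clear. Let $\|f\|_\rho<1$ and let $F=\sum a_i$ be given by Theorem \ref{thm: atoms}, with $N$ to be chosen. The sum $\sum|a_i(z)|$ is in general unbounded. The idea is to compare $F(z)$, term by term, with the value of $F$ at one well-chosen point of $V$.

We may assume $V\cap D\ne\emptyset$. We keep only the indices for which there is a point $x_i\in V\cap B(\zeta_i,1/2)$. By \eqref{eq: two sided}, the estimates \eqref{eq: atoms} hold with $x_i$ in place of $\zeta_i$. Put $d_i=d(x_i)$. We claim that there is an $N_0$ such that
\begin{equation}\label{eq: one scale}
\sum_{s/2<d_i\le s}\kappa(x_i,z)^{-N_0}\le C\qquad\text{for all }s>0,\ z\in D.
\end{equation}
Indeed, consider the indices in this sum with $\kappa(x_i,z)\le R$. By \eqref{eq: nested} their norms agree up to a factor $CR^{2a}$. In any one of these norms, the disjoint balls $B(\zeta_i,\epsilon)$ contain balls of radius $cR^{-2a}$ and lie within distance $CR^{2a+1}$ of $z$. So there are at most $CR^{2n(4a+1)}$ of them, and \eqref{eq: one scale} follows.

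Put $M=\max\{2,2(a+1)/\eta\}$ and take $N\ge N_0+M+2a+1$. Fix $z\in D$ and write $\kappa_i=\kappa(x_i,z)$. By \eqref{eq: one sided}, $d_i\kappa_i^M\to\infty$ as $d_i\to0$. So we can choose an index $o$ with
\begin{equation}\label{eq: minimal}
d_o\kappa_o^M\le d_i\kappa_i^M\qquad\text{for all }i.
\end{equation}
Write $\kappa_i'=\kappa(x_i,x_o)$.

Suppose first that $d_i\le d_o$. Then $\kappa_i^M\ge d_o/d_i$ by \eqref{eq: minimal}, and $\kappa_i'\ge d_o/d_i$ by \eqref{eq: one sided}. Hence
\begin{equation}\label{eq: fine}
|a_i(z)-a_i(x_o)|\le C\frac{d_i}{d_o}\big(\kappa_i^{-N_0}+\kappa_i'^{\,-N_0}\big).
\end{equation}

Suppose next that $d_i>d_o$, and put $\tau_i=\|z-x_o\|_{x_i}$. We apply \eqref{eq: nested} to $x_i$, $x_o$ and the vector $z-x_o$, once with the auxiliary point $z$ and once with the auxiliary point $x_o$. By \eqref{eq: minimal} we have $\kappa_o\le\kappa_i(d_i/d_o)^{1/M}$. Also $\kappa_i\le\kappa_i'+\tau_i$. Therefore
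\begin{align*}
\tau_i&\le C\kappa_i^a\kappa_o^{a+1}(d_o/d_i)^\eta\le C\kappa_i^{2a+1}(d_o/d_i)^{\eta/2},\\
\tau_i&\le C\kappa_i'^{\,a}\kappa_o(d_o/d_i)^\eta\le C\kappa_i'^{\,a}(\kappa_i'+\tau_i)(d_o/d_i)^{\eta/2}.
\end{align*}
Together these give $\min\{1,\tau_i\}\le C\min\{\kappa_i,\kappa_i'\}^{2a+1}(d_o/d_i)^{\eta/2}$. If $\tau_i\le1/2$ we integrate the second estimate in \eqref{eq: atoms} along the segment from $z$ to $x_o$, and otherwise we use the first. In both cases
\begin{equation}\label{eq: coarse}
\begin{split}
|a_i(z)-a_i(x_o)|&\le C\min\{1,\tau_i\}\big(\kappa_i^{-N}+\kappa_i'^{\,-N}\big)\\
&\le C\Big(\frac{d_o}{d_i}\Big)^{\eta/2}\big(\kappa_i^{-N_0}+\kappa_i'^{\,-N_0}\big).
\end{split}
\end{equation}

We sum \eqref{eq: fine} and \eqref{eq: coarse} over dyadic ranges of $d_i$ and use \eqref{eq: one scale}. This gives $|F(z)-F(x_o)|\le C$. Finally $|F(x_o)|=|f(x_o)|\le1$, since $x_o\in V$.
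\end{proof}

\begin{rmk}\label{rmk: modules}
Only the last sentence uses $r=1$. For a general sheaf $\mathfrak F$ with nested support, \eqref{eq: atoms} and \eqref{eq: one scale} give a lift with $|F|\le C\|f\|_\rho(1+|\log d|)$.
\end{rmk}

\subsection{Subspaces from which all bounded functions extend}
\begin{defi}
Let $\zeta_k\in V\cap D$ be a sequence, with adapted coordinates $w^k$. Its \emph{limit ideal} consists of the germs at $0\in\C^n$ which are uniform limits, on some fixed neighborhood of $0$, of sections of $\mathcal I$ written in the coordinates $w^k$. We say that $V$ is \emph{asymptotically reduced} in $D$ if every such sequence has a subsequence whose limit ideal is radical.
\end{defi}

\begin{thm}\label{thm: criterion}
Let $V$ be reduced, of pure dimension, and nested in $D$. Then every bounded holomorphic function on $V\cap D$ extends to a function in $H^\infty(D)$ if and only if $V$ is asymptotically reduced in $D$.
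\end{thm}
\begin{proof}
We may assume $\dim V<n$. We use the family of Section \ref{subsection: family} with $\overline D\subset U'$. Given a sequence $\zeta_k$, we pass to a subsequence whose coordinate maps lift to a convergent sequence $t_k\to t_\infty$ in some $K_\nu$. The sheaf $\mathcal H_\nu$ lives on the graph $z=b+Aw$. So near $w=0$ it defines a flat family of subspaces of $\C^n$. The fiber $V_k$ over $t_k$ is $V$ in the coordinates $w^k$. Let $V_\infty$ be the fiber over $t_\infty$. Its ideal at $0$ is the limit ideal of the sequence and of all its subsequences. Indeed, its generators extend to the family, and the other inclusion follows from Proposition \ref{prop: convergent} and Montel's theorem.

Suppose that all bounded functions extend and that $V_\infty$ is not reduced at $0$. Let $X$ be the subspace of $U_1\times\C^{n+1}$ defined by $\mathcal G_\nu$ over $t_\infty$. It is not reduced at the point $(\lim\zeta_k,1,0)$. By Theorem A there is a holomorphic function which vanishes on the set $X$ and has a nonzero class in $\OO_X$ at this point. Since $X$ is a cone, one of its homogeneous components $Q$, say of degree $m$, has the same two properties. Put
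$$
f_k(z):=Q\big(z,1,w^k(z)\big)\,\psi\big(w^k(z)\big)^{m+1}.
$$
We have $|f_k|\le C/(1+|w^k|)$ on $D$. If $z_k\in V\cap D$ and $w^k(z_k)$ is bounded, then the limit points of $(z_k,1,w^k(z_k))$ lie in $X$, so $f_k(z_k)\to0$. Hence $f_k\to0$ uniformly on $V\cap D$. Bounded holomorphic functions on a reduced space form a Banach space. So by the open mapping theorem there are $F_k\in H^\infty(D)$ with $F_k=f_k$ on $V\cap D$ and $F_k\to0$. Then $f_k-F_k$ is a section of $\mathcal I$ whose limit in the coordinates $w^k$ has a nonzero class in $\OO_{V_\infty,0}$. This is a contradiction.

Conversely let $V$ be asymptotically reduced. We claim that there are $\rho$ and $C$ such that every $f$ with $|f|\le1$ has a lift bounded by $C$ on $B(\zeta,\rho)$, for each $\zeta\in V\cap D$. By \eqref{eq: two sided} this gives $\|f\|_{\rho/4}\le C$, and Theorem \ref{thm: extension} finishes the proof.

If the claim fails, take $\zeta_k$ and $f_k$ which violate it for $\rho=1/k$ and $C=k$, and pass to a subsequence as above. Then $V_\infty$ is reduced near $0$. At its regular points the flat family is locally a product, so $V_\infty$ has the same pure dimension as $V$. Choose a linear projection $x$ and a small product neighborhood of $0$ on which $V_\infty$, and hence $V_k$ for large $k$, is a finite branched covering of a polydisc. Choose a linear function $y$ which separates the sheets of $V_\infty$ generically. Over a small open set $V_\infty$ is a disjoint union of graphs, and $V_k$ consists of the same number of graphs, converging to them. Let $p_j(x)$ be the points of $V_k$ over $x$ and put
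$$
P_k:=\prod_j\big(y-y(p_j(x))\big),\qquad Q_k:=\sum_jf_k(p_j(x))\prod_{l\ne j}\big(y-y(p_l(x))\big).
$$
By Riemann's extension theorem these functions are holomorphic, and they are uniformly bounded. By Vitali's theorem $P_k$ converges to the corresponding polynomial $P_\infty$ of $V_\infty$. On $V_k$ we have $Q_k=f_k\,\partial_yP_k$.

For large $k$, and for $k=\infty$, the function $\partial_yP_k$ is not a zero divisor on $V_k$. Multiply by it on the resolution of $\OO_{V_k}$ given by the flat family, and take the mapping cone. These cones satisfy the hypotheses of Proposition \ref{prop: convergent}. So on a fixed neighborhood of $0$ we have $Q_k=u_k\,\partial_yP_k$ modulo $\mathcal I$, with $u_k$ uniformly bounded. Then $u_k$ is a lift of $f_k$, which contradicts the choice of $f_k$.
\end{proof}

\section{A counterexample in the polydisc}\label{section: counterexample}
\begin{thm}\label{thm: counterexample}
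There are an algebraic hypersurface $V\subset\C^5$, smooth in $\D^5$, and a holomorphic function $f$ on $V\cap\D^5$ with $\|f\|_{1/2}<\infty$ which has no extension in $H^\infty(\D^5)$.
\end{thm}
\begin{proof}
By the Cayley transform we identify $\D^5$ with $\mathbb H^4\times\D$, where $\mathbb H$ is the upper half-plane. Let
$$
V:=\{z_5=(z_1-z_2)(z_3-z_4)\}.
$$
The functions with $\|f\|_{1/2}<\infty$ form a Banach space. By the open mapping theorem it is enough to show that the least norm of an extension is not bounded by a multiple of $\|f\|_{1/2}$.

Put $y_j=\operatorname{Im}z_j$, $\sigma=|z_1-\overline{z_2}|$ and $\tau=|z_3-\overline{z_4}|$. For $\lambda>0$ let
$$
E_\lambda(z_1,z_2):=\int_0^1e^{i\lambda(sz_1+(1-s)z_2)}\,ds .
$$
Its modulus is at most each of $1$, $2/(\lambda|z_1-z_2|)$ and $1/(\lambda\max\{y_1,y_2\})$. Hence it is at most $C/(1+\lambda\sigma)$. For an integer $L\ge2$ put
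$$
\phi:=\sum_{j=1}^{L^2}E_{2^j}(z_1,z_2)\,E_{2^{-j}/L}(z_3,z_4),\qquad\text{so that}\qquad|\phi|\le C\Big(1+\log^+\frac L{\sigma\tau}\Big).
$$
Let $f$ be the restriction of $z_5\phi$ to $V$. The balls $B(\zeta,1/2)$ are products of discs of bounded hyperbolic diameter, so $\sigma$ and $\tau$ vary by a bounded factor on each of them. If $\sigma\tau\ge1$ at $\zeta$ we use the lift $z_5\phi$. Otherwise we use the lift $(z_1-z_2)(z_3-z_4)\phi$, whose modulus is at most $\sigma\tau|\phi|$. This shows that
\begin{equation}\label{eq: small local norm}
\|f\|_{1/2}\le C\log L .
\end{equation}

Let $F$ be an extension of $f$ with $|F|\le S$. We apply $\partial_2\partial_4$ to the identity
$$
F\big(z_1,\dots,z_4,(z_1-z_2)(z_3-z_4)\big)=(z_1-z_2)(z_3-z_4)\phi
$$
at $z_2=z_1$, $z_4=z_3$. With $\lambda_j=(2^j,2^{-j}/L)$ and $Z=(z_1,z_3)$ we get
$$
g(Z)+h(Z)=\sum_{j=1}^{L^2}e^{i\lambda_j\cdot Z},
$$
where $g$ and $h$ are the values of $\partial_2\partial_4F$ and $\partial_5F$ at $(z_1,z_1,z_3,z_3,0)$. By Cauchy's estimates, $|g|\le S/(y_1y_3)$ and $|h|\le S$.

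Let $g_j$ and $h_j$ be the limits of the averages of $ge^{-i\lambda_j\cdot Z}$ and $he^{-i\lambda_j\cdot Z}$ over $\re Z\in[-R,R]^2$, along a sequence $R\to\infty$ for which they all exist. By Cauchy's theorem they do not depend on $(y_1,y_3)$, and $g_j+h_j=1$. Taking $y_1=2^{-j}$ and $y_3=2^jL$ gives $|g_j|\le e^2S/L$. Letting $(y_1,y_3)\to0$ in Bessel's inequality gives $\sum_j|h_j|^2\le S^2$, so $|h_j|\le S/L$ for some $j$. Therefore $S\ge L/(e^2+1)$. Since $L$ is arbitrary, comparison with \eqref{eq: small local norm} completes the proof.
\end{proof}

\begin{thebibliography}{AgM05}
\bibitem[AgM05]{AgM05} J. Agler and J. E. McCarthy. Distinguished varieties. \emph{Acta Math.}, 194:133--153, 2005.

\bibitem[Ale06]{Ale06} W. Alexandre. Probl\`emes d'extension dans les domaines convexes de type fini. \emph{Math. Z.}, 253:263--280, 2006.

\bibitem[AM11]{AM11} W. Alexandre and E. Mazzilli. Extension with growth estimates of holomorphic functions defined on singular analytic spaces. arXiv:1101.4200, 2011.

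\bibitem[AM18]{AM18} W. Alexandre and E. Mazzilli. Extension of holomorphic functions defined on singular complex hypersurfaces with growth estimates in strictly pseudoconvex domains of $\C^n$. arXiv:1802.04033, 2018.

\bibitem[Ama83]{Ama83} E. Amar. Extension de fonctions holomorphes et courants. \emph{Bull. Sci. Math.}, 107:25--48, 1983.

\bibitem[And03]{And03} M. Andersson. Integral representation with weights I. \emph{Math. Ann.}, 326:1--18, 2003.

\bibitem[And06]{And06} M. Andersson. Integral representation with weights II, division and interpolation. \emph{Math. Z.}, 254:315--332, 2006.

\bibitem[AW07]{AW07} M. Andersson and E. Wulcan. Residue currents with prescribed annihilator ideals. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 40:985--1007, 2007.

\bibitem[Die05]{Die05} K. Diederich. Fine analysis on lineally convex domains of finite type. arXiv:math/0511121, 2005.

\bibitem[DM97]{DM97} K. Diederich and E. Mazzilli. Extension and restriction of holomorphic functions. \emph{Ann. Inst. Fourier}, 47:1079--1099, 1997.

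\bibitem[DM01]{DM01} K. Diederich and E. Mazzilli. Extension of bounded holomorphic functions in convex domains. \emph{Manuscripta Math.}, 105:1--12, 2001.

\bibitem[Dou66]{Dou66} A. Douady. Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e. \emph{Ann. Inst. Fourier}, 16:1--95, 1966.

\bibitem[Fri67]{Fri67} J. Frisch. Points de platitude d'un morphisme d'espaces analytiques complexes. \emph{Invent. Math.}, 4:118--138, 1967.

\bibitem[Hen72]{Hen72} G. M. Henkin. Continuation of bounded holomorphic functions from submanifolds in general position to strictly pseudoconvex domains. \emph{Math. USSR-Izv.}, 6:536--563, 1972.

\bibitem[HLT73]{HLT73} H. Hironaka, M. Lejeune-Jalabert, and B. Teissier. Platificateur local en g\'eom\'etrie analytique et aplatissement local. \emph{Ast\'erisque}, 7--8:441--463, 1973.

\bibitem[HP84]{HP84} G. M. Henkin and P. L. Polyakov. Prolongement des fonctions holomorphes born\'ees d'une sous-vari\'et\'e du polydisque. \emph{C. R. Acad. Sci. Paris S\'er. I}, 298:221--224, 1984.

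\bibitem[JL21]{JL21} J. Johansson and R. L\"ark\"ang. An explicit isomorphism of different representations of the Ext functor using residue currents. arXiv:2109.00480, 2021.

\bibitem[Kne10]{Kne10} G. Knese. Polynomials defining distinguished varieties. \emph{Trans. Amer. Math. Soc.}, 362:5635--5655, 2010.

\bibitem[McN94]{McN94} J. D. McNeal. Estimates on the Bergman kernels of convex domains. \emph{Adv. Math.}, 109:108--139, 1994.

\bibitem[Tem95]{Tem95} V. N. Temlyakov. An inequality for trigonometric polynomials and its application for estimating the entropy numbers. \emph{J. Complexity}, 11:293--307, 1995.

\bibitem[TT78]{TT78} D. Toledo and Y. L. L. Tong. Duality and intersection theory in complex manifolds. I. \emph{Math. Ann.}, 237:41--77, 1978.

\bibitem[Wei24]{Wei24} Z. Wei. Residue currents of cohesive modules and the generalized Poincar\'e-Lelong formula on complex manifolds. arXiv:2409.17362, 2024.
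\end{thebibliography}

\end{document}
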